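# A High-Dimensional Invariance Principle at the Komlós–Major–Tusnády Rate, and the VAR Bootstrap for Nonlinear Statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an invariance principle for $N$ dependent partial sum paths of length $T$, where $N$ may be exponentially larger than $T$. It covers the maximum of any family of Lipschitz functionals that each involve only a few of the paths, and it needs neither convexity nor smoothness. For steps with bounded coordinates and nondegenerate covariance, the error is of order $\log(NT)/\sqrt T$ up to a power of $\log T$. This order is optimal, and it holds even where no coupling of the paths themselves exists. We deduce that the sparse vector autoregressive multiplier bootstrap approximates all such statistics. This gives tests of asymptotically exact size for unit roots and sparse cointegration among exponentially many series.

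## 1 Introduction

We develop Gaussian and bootstrap approximations for nonlinear functionals of high-dimensional partial sum paths. Adamek, Smeekes and Wilms (2023), henceforth ASW, showed that a multiplier bootstrap based on a sparsely estimated vector autoregression (VAR) is consistent for the largest of $N\gg T$ sample means. They present this as the beginning of a more general theory. In low dimensions, much of that theory rests on Donsker's theorem, which governs unit root, cointegration and stationarity tests. These statistics are not approximate means, their limits are not Gaussian, and their acceptance regions are often not convex. We supply a counterpart of Donsker's theorem for $N\gg T$, with a nearly optimal rate.

Two lines of work come closest. The first, begun by Chernozhukov, Chetverikov and Kato (2013), approximates the probability that a high-dimensional sum lies in a rectangle. The rate $T^{-1/2}$ is now known there, up to logarithms or exactly; see Chernozhukov, Chetverikov and Koike (2023), Aronow and Lopatto (2026), Lopes and Masini (2026), Chernozhukov et al. (2026) and, for time series, Jirak, Peer and Wu (2026). These results concern maxima of linear statistics. Bücher and Decker (2026) treat maxima of norms of CUSUM processes, which are still convex.

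The second line couples the whole path with a Gaussian one, following Komlós, Major and Tusnády (1975, 1976; KMT) and Zaitsev (1998). It covers every Lipschitz functional, but the dimension enters polynomially. For instance, Mies and Steland (2023) work with $N=o(T^{1/3})$. Under coordinatewise moment conditions, some such restriction is unavoidable (Proposition 1). The bootstrap panel unit root tests of Palm, Smeekes and Urbain (2011) and Smeekes (2015) are justified for fixed $N$.

Our main result, Theorem 1, allows arbitrary Lipschitz functionals, as in the second line, with the logarithmic dependence on $N$ of the first. The one structural requirement on the statistic is that each functional under the maximum involves a limited number of series. To our knowledge, no such result was available for exponentially large $N$, at any rate of convergence.

Section 2 describes the bootstrap and the statistics. Section 3 states the invariance principle, its optimality, and an anti-concentration inequality for non-convex statistics. Sections 4 and 5 treat the VAR and its bootstrap, Section 6 treats unit roots and cointegration, and Section 7 concludes. All proofs are in the appendices.

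*Notation.* Throughout, $N\ge1$, $T\ge3$, $\ell=\log T$ and $L=\log(NT)$. For a matrix or tensor, $\|\cdot\|_{\max}$ is the largest absolute entry and $\|\cdot\|_1$ the sum of absolute entries. We write $\|\cdot\|_\infty$ for the maximum norm of a vector and the operator norm it induces, $|v|$ for the Euclidean norm, and $\|a\|_0$ for the number of nonzero entries. For an $N\times T$ array $x$ with columns $x_t$, $\mathsf S(x)$ is the array with columns $x_1+\dots+x_t$. Constants $c,C$ may change between occurrences and depend only on the constants in the assumptions in force. Bootstrap probability is denoted by $\mathbb P^*$.

## 2 Vector Autoregressive Bootstrap

### 2.1 Bootstrap for Paths

Consider the $N$-dimensional model
$$x_t=\sum_{j=1}^K A_jx_{t-j}+\epsilon_t,\qquad y_t=x_1+\dots+x_t,\qquad t=1,\dots,T,\tag{1}$$
with $x_t=\epsilon_t=0$ for $t<1$. The object of interest is the path array $Y=T^{-1/2}\mathsf S(x)$. We use the algorithm of ASW, but retain the whole path.

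1. Compute estimates $\hat A_1,\dots,\hat A_K$, for example by the lasso, and residuals $\hat\epsilon_t$.
2. Draw independent $N(0,1)$ multipliers $\gamma_1,\dots,\gamma_T$.
3. Generate $x_t^*=\sum_j\hat A_jx^*_{t-j}+\gamma_t\hat\epsilon_t$ from zero initial values, and set $Y^*=T^{-1/2}\mathsf S(x^*)$.

### 2.2 Maxima of Path Functionals

Let $\mathcal F_k$ be the class of functions $F=\max_c f_c$ on $\mathbb R^{N\times T}$ with the following properties. The index $c$ ranges over a finite set of any size. Each $f_c$ depends only on the rows in a set $S_c$ with $|S_c|\le k$, and
$$|f_c(w)-f_c(\tilde w)|\le\|w-\tilde w\|_{\max}.$$
The sets $S_c$ may overlap in any way. Three examples show the scope.

* **Means.** The choice $f_j(w)=|w_{j,T}|$ gives the statistic of ASW.
* **Unit roots.** For unit long-run variances, the modified Dickey–Fuller statistic of Stock (1999) is $(w_{j,T}^2-1)/(2q_j)$, where $q_j=T^{-1}\sum_tw_{j,t}^2$. For $u\ge0$, all $N$ statistics are at least $-u$ exactly when $F\le-(1+2u)^{-1/2}$, where $f_j=-\{(w_{j,T}^2+2uq_j)/(1+2u)\}^{1/2}$.
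* **Arbitrary events.** If $\mathcal A_c$ is any nonempty set of paths of the series in $S_c$, take $f_c$ to be the distance to $\mathcal A_c$. Then $\{F\le r\}$ is the intersection of the $r$-neighbourhoods of the sets $\mathcal A_c$.

We call two random arrays $V,W$ **$(\delta,p)$-close on $\mathcal F_k$** if, for all $F\in\mathcal F_k$ and $r\in\mathbb R$,
$$\mathbb P(F(V)\le r)\le\mathbb P(F(W)\le r+\delta)+p,$$
and the same holds with $V$ and $W$ exchanged. This is a property of the two laws, and both parameters add along chains. It holds whenever $\mathbb P(\|V-W\|_{\max}>\delta)\le p$. By the third example, for $N=1$ it is a bound of Prokhorov type on path space.

## 3 High-Dimensional Invariance Principle

**Theorem 1 (Invariance principle).** *Let $X_1,\dots,X_T$ be independent centered vectors in $\mathbb R^N$ with $\|X_t\|_\infty\le b$. Let $Z_t\sim N(0,\Sigma_t)$ be independent, with $\Lambda_{\min}(\Sigma_t)\ge\lambda$ for some $0<\lambda\le b^2$. Suppose that*
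$$\Big\|\sum_{t\in I}\big(\mathbb EX_tX_t^\top-\Sigma_t\big)\Big\|_{\max}\le\Delta\sqrt{|I|}\quad\text{for every interval }I\subset\{1,\dots,T\}.\tag{2}$$
*Let $k\log N\le T$ and $q\ge1$. Then $\mathsf S(X)$ and $\mathsf S(Z)$ are $(\delta,T^{-q})$-close on $\mathcal F_k$, where*
$$\delta=C_q\left(\frac{k^4\ell^4b^3L}{\lambda}+k^2\ell^2\Delta\sqrt{\frac L\lambda}\right)$$
*and $C_q$ depends only on $q$.*

If the covariances match and $b,\lambda,k$ are fixed, the error for the paths divided by $\sqrt T$ is
$$O\big(\log(NT)\,(\log T)^4/\sqrt T\big).$$
Condition (2) also admits the singular, time-varying covariances that arise in the multiplier bootstrap.

For $N=1$, the theorem gives the Prokhorov form of the KMT theorem for bounded steps, up to logarithms. For rectangles, combining it with Nazarov's inequality gives a Kolmogorov error of order $\ell^4L^{3/2}/\sqrt T$. In that special case the bounds of Chernozhukov et al. (2026) are better, since they save logarithms and need no eigenvalue condition. We can drop that condition at the cost of a slower rate, $T^{-1/6}$ after normalization.

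**Corollary 1 (Arbitrary covariance).** *Let the $X_t$ be as in Theorem 1, and let $Z_t\sim N(0,\mathbb EX_tX_t^\top)$ be independent, with possibly singular covariances. If $k^4\ell^4L\le T$, then $\mathsf S(X)$ and $\mathsf S(Z)$ are $(\delta,T^{-q})$-close on $\mathcal F_k$ with $\delta=C_qb(k^4\ell^4L)^{2/3}T^{1/3}$.*

Theorem 1 is optimal up to the factor $\ell^4$, and it cannot be derived from a coupling of the paths.

**Proposition 1 (Sharpness).** *In both parts, the $X_t$ are i.i.d. with entries $\pm1$ and identity covariance, and the $Z_t$ are i.i.d. $N(0,I)$.*

1. *If the entries of $X_t$ are independent, $L\ge6$ and $\log N\le T$, then $\mathsf S(X)$ and $\mathsf S(Z)$ are not $(L/24,1/2)$-close on $\mathcal F_1$.*
2. *If $N$ is a power of two, there is a law of $X_t$ such that every coupling satisfies*
$$\mathbb P\big(\|\mathsf S(X)-\mathsf S(Z)\|_{\max}\le\sqrt T/2\big)\le(2N)^T(2/5)^N.$$
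*This tends to zero as $T\to\infty$ with $N\ge T^2$.*

The proof of Theorem 1 interpolates between $X$ and $Z$ and uses three ideas.

First, the interpolation error is not small for a fixed threshold $r$. We show instead that it is dominated by the derivative in $r$, so that a slow drift of the threshold absorbs it.

Second, we expand a derivative at one time point over the dyadic intervals containing that point. One factor in each term is a Haar-type direction, and the Lipschitz property makes these directions summable over a whole dyadic level. The other factors are moved onto Gaussian noise.

Third, the resulting sums over pairs of series must be bounded with only a logarithmic cost in $N$. Once each series is restricted to two candidate paths, the acceptance region becomes a Boolean formula in conjunctive normal form of width $k$. Håstad's switching lemma then gives the required bound.

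Several ingredients are borrowed. The dyadic scheme goes back to KMT. Slepian–Stein interpolation, with smoothing by the Gaussian part, is standard for rectangles (Fang and Koike, 2021; Lopes, 2022; Chernozhukov, Chetverikov and Koike, 2023). So is bounding derivatives by the mass of a boundary layer, and Chernozhukov et al. (2026) also use logistic smoothing. Deriving Fourier bounds from the switching lemma is due to Linial, Mansour and Nisan (1993) and Mansour (1995); see also Tal (2017). What we add is the weighted relative bound of Lemma A.2 and its use across all time scales at once.

To turn closeness into Kolmogorov distance, we need anti-concentration. Nazarov's inequality requires a convex polyhedron, whereas the next result requires only homogeneity.

**Theorem 2 (Anti-concentration).** *Let $Z_t$ be i.i.d. $N(0,\Sigma)$ with $\Lambda_{\min}(\Sigma)\ge1/C$ and $\|\Sigma\|_{\max}\le C$, and put $W=T^{-1/2}\mathsf S(Z)$. Let $F\in\mathcal F_k$ satisfy $F(sw)=sF(w)$ for all $s>0$. Then, for $r\ne0$ and $0<\delta\le|r|/2$,*
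$$\mathbb P(|F(W)-r|\le\delta)\le Ck^4L\Big(1+\frac L{r^2}\Big)\frac\delta{|r|}+\frac1T.$$

## 4 Application to VAR Models

Let $\mathbb A$ be the companion matrix of (1), and let $B_j$ be the upper left $N\times N$ block of $\mathbb A^j$. Put $\mathcal B=\sum_{j\ge0}B_j$. Hats denote the estimated versions. Our assumptions are those of ASW, with a time-invariant error covariance and a bounded constant in Assumption 3.

**Assumption 1.** The $\epsilon_t$ are independent and centered, with common covariance $\Sigma_\epsilon$. The matrix $\Sigma=\mathcal B\Sigma_\epsilon\mathcal B^\top$ satisfies $\Lambda_{\min}(\Sigma)\ge1/C$.

**Assumption 2.** One of the following holds.

1. The $\epsilon_{j,t}$ have sub-Gaussian norms at most $C$. We then set $p_T=1/T$ and $b_T=C_1\sqrt L$, with $C_1\ge1$ large.
2. $\mathbb E|\epsilon_{j,t}|^m\le C$ for some $m>2$. We then choose any $p_T\in[1/T,1]$ and set $b_T=(NT/p_T)^{1/m}$.

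**Assumption 3.** $\|\mathbb A^j\|_\infty\le C\vartheta^j$ for all $j\ge0$ and a constant $\vartheta<1$.

**Assumption 4.** With probability at least $1-p_T'$,
$$\|\hat{\mathbb A}-\mathbb A\|_\infty\le\xi_{N,T},\qquad\max_j\frac1T\sum_t(\hat\epsilon_{j,t}-\epsilon_{j,t})^2\le\phi_{N,T}.$$

Let $W$ be the Gaussian array of Theorem 2 for this $\Sigma$, and define
$$\delta_{N,T}=\frac{k^4\ell^6b_T^3L}{\sqrt T}+\sqrt L\Big(\xi_{N,T}+\sqrt{\phi_{N,T}}\Big).$$
From now on we suppose that $\delta_{N,T}\le c$ for a sufficiently small constant $c$.

**Theorem 3 (Invariance principle for the VAR).** *Under Assumptions 1–3, $Y$ and $W$ are $(C\delta_{N,T},Cp_T)$-close on $\mathcal F_k$.*

## 5 Bootstrap Consistency

**Theorem 4 (Bootstrap consistency).** *Under Assumptions 1–4, the following holds with probability at least $1-Cp_T-p_T'$. Conditionally on the sample, $Y^*$ and $W$ are $(C\delta_{N,T},C/T)$-close on $\mathcal F_k$. In particular, for all $F\in\mathcal F_k$ and all $r$,*
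$$\mathbb P(F(Y)\le r-C\delta_{N,T})-Cp_T\le\mathbb P^*(F(Y^*)\le r)\le\mathbb P(F(Y)\le r+C\delta_{N,T})+Cp_T.$$

A single event serves all of $\mathcal F_k$. Beyond the error of the invariance principle, the only cost is the estimation error of the VAR, multiplied by $\sqrt L$.

## 6 Unit Roots and Sparse Cointegration with the Lasso

Under (1) and Assumption 1, all components of $y_t$ are integrated and there is no cointegration. Fix $k$. To test this hypothesis against the existence of a stationary combination of at most $k$ series, consider
$$R=\min_{1\le\|a\|_0\le k}\frac{T^{-2}\sum_t(a^\top y_t)^2}{a^\top\hat\Sigma a},\qquad\hat\Sigma=\hat{\mathcal B}\Big(\frac1T\sum_t\hat\epsilon_t\hat\epsilon_t^\top\Big)\hat{\mathcal B}^\top.$$
For $k=1$, this is the square of the smallest of $N$ modified Sargan–Bhargava unit root statistics (Stock, 1999). For $k=2$, it also searches all pairs for cointegration. Define $R^*$ from the bootstrap paths, with the same $\hat\Sigma$, and let $\hat c_\alpha$ be its conditional $\alpha$-quantile. The test rejects when $R<\hat c_\alpha$.

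**Corollary 2 (Exact size).** *Let Assumptions 1–4 hold, let $k$ be fixed, and put $\eta_{N,T}=L^{7/2}\delta_{N,T}+p_T+p_T'$. With probability at least $1-C\eta_{N,T}$,*
$$\sup_u|\mathbb P(R\le u)-\mathbb P^*(R^*\le u)|\le C\eta_{N,T}.$$
*Moreover, $\sup_{0<\alpha<1}|\mathbb P(R<\hat c_\alpha)-\alpha|\le C\eta_{N,T}$. The constants may depend on $k$.*

As an example, take the lasso setting of Corollary 2 in ASW. There the errors are Gaussian, $\log N\sim T^{\mathsf a}$, and each row of $\mathbb A$ has $O(T^{\mathsf b})$ nonzero entries. Assumption 4 is stated there with
$$\xi_{N,T}=C\ell^{5/2}T^{(5\mathsf a+2\mathsf b-1)/2},\qquad\phi_{N,T}=C\ell^5T^{5\mathsf a+\mathsf b-1}.$$
These rates give
$$L^{7/2}\delta_{N,T}\le C\ell^6T^{6\mathsf a-1/2}+C\ell^{5/2}T^{(13\mathsf a+2\mathsf b-1)/2}.$$
The test therefore has asymptotically exact size when $13\mathsf a+2\mathsf b<1$. This is the same condition that ASW need for means.

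## 7 Conclusion

For maxima of functionals that each involve a few series, Donsker's theorem survives in exponentially high dimension at the KMT rate, up to powers of $\log T$. The sparse VAR bootstrap inherits this property, which takes it beyond approximate means to statistics with non-Gaussian limits.

Some questions remain. We do not know whether the factor $\ell^4$ can be removed, or whether the rate of Theorem 1 holds for singular covariances. The powers of $L$ in Theorem 2 and Corollary 2 are not optimized. Corollary 2 concerns size only, and we have not studied power.

## Appendix A. Preliminary Lemmas

A $\varrho$-random restriction of a function on $\{-1,1\}^N$ leaves each bit free with probability $\varrho$ and otherwise fixes it to a uniform sign, independently across bits.

**Lemma A.1** (Håstad, 1986; see O'Donnell, 2014, Section 4.4). *Let a Boolean function be a conjunction of any number of clauses, each with at most $k$ literals. Let $D$ be its decision tree depth after a $\varrho$-random restriction, where $\varrho\le1/5$. Then $\mathbb P(D\ge j)\le(5\varrho k)^j$ for all integers $j\ge0$.*

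Below, $\partial_{j,v}$ denotes the derivative with respect to the $j$th vector argument, or the $j$th row of an array, in direction $v$.

**Lemma A.2.** *Let $\zeta=(\zeta_1,\dots,\zeta_N)$ consist of independent standard Gaussian vectors of a common finite dimension. For $c$ and $i$ in finite sets, let $g_c\in[0,1]$ and $G_{c,i}$ be measurable functions of $(\zeta_j)_{j\in S_c}$, where $|S_c|\le k$. Suppose that $\bar G_c:=\sum_i|G_{c,i}|\le1$. Put*
$$U=\prod_cg_c,\qquad H_i=U\sum_c(1-g_c)G_{c,i},\qquad\bar H=U\sum_c(1-g_c)\bar G_c,$$
*and let $h_i(z)=\mathbb EH_i(\zeta+z)$ and $\bar h(z)=\mathbb E\bar H(\zeta+z)$. For $\kappa\ge1$, let $\Gamma=C_0k(k+\kappa)\sqrt{\log N+\kappa}$, where $C_0\ge1$ is a large absolute constant. Then, at every $z$ and for all $v,\tilde v$,*
$$\sum_{i,j}|\partial_{j,v}h_i|\le\Gamma|v|(\bar h+e^{-\kappa}),\qquad\sum_{i,j,l}|\partial_{j,v}\partial_{l,\tilde v}h_i|\le\Gamma^2|v||\tilde v|(\bar h+e^{-\kappa}).\tag{A.1}$$
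*Moreover,*
$$\sum_{j,l}|\partial_{j,v}\partial_{l,v}\mathbb EU(\zeta+z)|\le Ck^4\log(eN)|v|^2.\tag{A.2}$$

**Lemma A.3.** *Under Assumptions 1–4, there is an event $\mathcal E$ of probability at least $1-Cp_T-p_T'$ on which the bounds of Assumption 4 hold, together with the following.*

1. *$\max_{j,t}|\epsilon_{j,t}|\le b_T$ and $\max_j\sum_t\epsilon_{j,t}^2\le CT$.*
2. *$\|\sum_{t\in I}(\epsilon_t\epsilon_t^\top-\Sigma_\epsilon)\|_{\max}\le Cb_T^2\sqrt{|I|L}$ for every interval $I$.*
3. *$\sum_j\|\hat B_j-B_j\|_\infty\le C\xi_{N,T}$ and $\|\hat\Sigma-\Sigma\|_{\max}\le C\delta_{N,T}$.*

## Appendix B. Proofs

### Proof of Lemma A.2

Absorbing the shift into the functions, we may take $z=0$ and $|v|=|\tilde v|=1$. Put $\mu=\sum_c(1-g_c)$. Since $U\le e^{-\mu}$, the functions $H_i$ are bounded.

Let $\varphi_j=v^\top\zeta_j$, $\psi_j=\tilde v^\top\zeta_j$ and $\chi_j=\varphi_j\psi_j-v^\top\tilde v$. Each is a centered function of $\zeta_j$. Differentiating the Gaussian density gives
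$$\partial_{j,v}h_i=\mathbb E[H_i\varphi_j],\qquad\partial_{j,v}\partial_{j,\tilde v}h_i=\mathbb E[H_i\chi_j],\qquad\partial_{j,v}\partial_{l,\tilde v}h_i=\mathbb E[H_i\varphi_j\psi_l]\quad(j\ne l).$$

*Step 1: reduction to bits.* Take independent copies $\zeta_j^+,\zeta_j^-$ and an independent uniform $\omega\in\{-1,1\}^N$, and realize $\zeta_j$ as $\zeta_j^{\omega_j}$. Take further independent variables $\upsilon_c,\upsilon_c'$, uniform on $[0,1]$. Define
$$\mathbf U=\prod_c\mathbb 1\{\upsilon_c\le g_c\},\quad\mathbf V_c=\mathbb 1\{\upsilon_c'>g_c\},\quad\mathbf H_i=\mathbf U\sum_c\mathbf V_cG_{c,i},\quad\bar{\mathbf H}=\mathbf U\sum_c\mathbf V_c\bar G_c.$$
Then $\mathbb E[\mathbf H_i\mid\zeta]=H_i$ and $\mathbb E\bar{\mathbf H}=\bar h$. Also,
$$\mathbb E\bar{\mathbf H}^2\le\mathbb E[e^{-\mu}(\mu+\mu^2)]\le1.\tag{B.1}$$

Let $\mathcal G$ be generated by all the variables except $\omega$. Given $\mathcal G$, each factor of $\mathbf U$ is a Boolean function of at most $k$ bits. Hence $\mathbf U$ is a conjunction of clauses with at most $k$ literals. Each $\mathbf V_cG_{c,i}$ depends only on the bits in $S_c$.

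Write $\hat{\mathbf H}_i(S)=\mathbb E[\mathbf H_i\prod_{j\in S}\omega_j\mid\mathcal G]$. Put $\varphi_j^\circ=\{\varphi_j(\zeta_j^+)-\varphi_j(\zeta_j^-)\}/2$, and define $\psi_j^\circ$ and $\chi_j^\circ$ likewise. Then
$$2\omega_j\varphi_j^\circ=\varphi_j(\zeta_j)-\varphi_j(\zeta_j^{-\omega_j}).$$
The unused copies $\zeta_j^{-\omega_j}$ are independent of each other and of $(\zeta,\upsilon,\upsilon')$, and the functions are centered. Therefore
$$\mathbb E[H_i\varphi_j]=2\mathbb E[\hat{\mathbf H}_i(\{j\})\varphi_j^\circ],\qquad\mathbb E[H_i\varphi_j\psi_l]=4\mathbb E[\hat{\mathbf H}_i(\{j,l\})\varphi_j^\circ\psi_l^\circ]\quad(j\ne l).\tag{B.2}$$
The first identity also holds for $\chi_j$.

*Step 2: random restriction.* Choose each bit to be free with probability $\varrho=1/(10k)$, independently, and fix the other bits at their values in $\omega$. Let $D$ be the decision tree depth of the restriction of $\mathbf U$. Lemma A.1 gives $\mathbb P(D\ge j\mid\mathcal G)\le2^{-j}$.

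Fix $c$. Run an optimal tree for the restricted $\mathbf U$, and then query the remaining free bits in $S_c$. This partitions the cube of free bits into subcubes of codimension at most $D+k$, on each of which $\mathbf U\mathbf V_cG_{c,i}$ is constant.

The indicator of a subcube of codimension $n$ has $\binom ns$ nonzero Fourier coefficients of degree $s$. Each has modulus $2^{-n}$, which is the measure of the subcube. So the absolute degree-$s$ coefficients of the restricted $\mathbf U\mathbf V_cG_{c,i}$ sum to at most $\binom{D+k}s$ times the mean of $\mathbf U\mathbf V_c|G_{c,i}|$ over the free bits.

For any function, the coefficient of $S$ in its restriction, averaged over restrictions, equals $\varrho^{|S|}$ times the original coefficient. (The restricted coefficient is zero unless all bits in $S$ are free.) Summing over $c$ and $i$ therefore gives
$$\sum_i\sum_{|S|=s}|\hat{\mathbf H}_i(S)|\le(10k)^s\,\mathbb E\Big[\binom{D+k}s\bar{\mathbf H}\Bigm|\mathcal G\Big],\qquad s=1,2.$$
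Put $Q=20k(D+k)$ and $\bar\varphi=\max_j|\varphi_j^\circ|$, and define $\bar\psi$ and $\bar\chi$ likewise. By (B.2),
$$\sum_{i,j}|\partial_{j,v}h_i|\le\mathbb E[Q\bar\varphi\,\bar{\mathbf H}],\qquad\sum_{i,j,l}|\partial_{j,v}\partial_{l,\tilde v}h_i|\le\mathbb E\big[(Q\bar\chi+Q^2\bar\varphi\bar\psi)\bar{\mathbf H}\big].$$

*Step 3: moments.* For a random variable $M\ge0$, split at $M_0=e\|M\|_{L_{2\kappa+2}}$. We have $\mathbb E[M^2\mathbb 1\{M>M_0\}]\le M_0^2e^{-2\kappa}$. The Cauchy–Schwarz inequality and (B.1) then give
$$\mathbb E[M\bar{\mathbf H}]\le e\|M\|_{L_{2\kappa+2}}(\bar h+e^{-\kappa}).$$
For $s\ge1$, geometric and Gaussian tail bounds give
$$\|Q\|_{L_s}\le Ck(k+s),\qquad\|\bar\varphi\|_{L_s}+\|\bar\psi\|_{L_s}\le C\sqrt{\log N+s},\qquad\|\bar\chi\|_{L_s}\le C(\log N+s).$$
Hölder's inequality now proves (A.1).

For (A.2), append a factor $g_0=1/2$ with $G_0=1$, and set all other $G_c$ to zero. Then $H=\bar H=U/4$, and we apply (A.1) with $\kappa=1$. ∎

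### Proof of Theorem 1

By scaling, assume $b=1$, so that $\lambda\le1$. Merging functionals with the same set $S_c$, we may assume that there are at most $N^k$ of them. Mollification preserves the sets $S_c$ and the Lipschitz constant, and changes $F$ uniformly by an arbitrarily small amount. So we may also assume that each $f_c$ has bounded derivatives of all positive orders. We regard $F$ and $f_c$ as functions of the increments $x$, that is, we compose them with $\mathsf S$.

Let $A=\log(8N^kT^q)$, so that $A\le C_qT$. Choose $\kappa=C_q\ell$ so large that $ATe^{-\kappa}\le T^{-q}/4$. The constant of Lemma A.2 then satisfies
$$1\le\Gamma\le C_qk^2\ell\sqrt L.$$

*Step 1: dyadic directions.* Let $n=\lceil\log_2T\rceil$. For each level $h=0,\dots,n$, partition $\{1,\dots,T\}$ into consecutive intervals of length $2^h$, the last possibly shorter. These intervals are the nodes of a tree, where nodes at different levels count as distinct. Write $I^+$ for the parent of $I$, and set
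$$a_I=\mathbb 1_I/|I|\in\mathbb R^T,\qquad d_I=a_I-a_{I^+},$$
with $a_{I^+}=0$ at the root. Then $a_I$ is the sum of the $d_J$ over $I$ and its ancestors. At level $0$, $a_{\{t\}}$ is the unit vector $e_t$.

The partial sums of $d_I$ lie in $[-1,1]$. Except at the root, they vanish outside $I^+$. Hence any combination of the $d_I$ from one level, with coefficients $\pm1$, has partial sums bounded by $2$.

Put $G^I_{c,i}=\partial_{i,d_I}f_c$ and $\bar G_c^I=\sum_i|G_{c,i}^I|$. Choosing the signs separately in each row and using the Lipschitz property, we obtain at every point
$$\bar G_c^I\le1,\qquad\sum_{I\text{ at level }h}\bar G_c^I\le2.\tag{B.3}$$

*Step 2: smoothing.* Let $\nu$ have independent rows
$$\nu_j=\Gamma\sqrt{n+1}\,\sum_I\zeta_{j,I}\,d_I,$$
where the $\zeta_{j,I}$ are independent standard normal variables. Write $Z=Z^\circ+\sqrt\lambda\,Z^\bullet$, where $Z_t^\circ\sim N(0,\Sigma_t-\lambda I)$ and $Z^\bullet$ has i.i.d. standard normal entries. Take $X,Z^\circ,Z^\bullet,\nu$ independent. For $\theta\in[0,1]$, define
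$$V_\theta=\sqrt{1-\theta}\,X+\sqrt\theta\,Z^\circ,\qquad\eta_\theta=\sqrt{\theta\lambda}\,Z^\bullet+\nu.$$
For a number $\beta>0$ chosen below, put
$$g_c=\frac1{1+e^{\beta(f_c-r)}},\qquad U(x,r)=\prod_cg_c,\qquad\Psi(\theta,r)=\mathbb EU(V_\theta+\eta_\theta,r).$$

Fix $\theta\in(0,1)$ and $r$. With all integrands evaluated at $x+\eta_\theta$, define
$$u(x)=\mathbb EU,\qquad m_I(x)=\beta\,\mathbb E\Big[U\sum_c(1-g_c)\bar G_c^I\Big],\qquad\rho=\beta e^{-\kappa}.$$
Direct differentiation gives
$$\partial_{i,d_I}u=-\beta\,\mathbb E\Big[U\sum_c(1-g_c)G_{c,i}^I\Big],\qquad\partial_ru=\beta\,\mathbb E\Big[U\sum_c(1-g_c)\Big].$$
Each level has at most $T$ nodes, so (B.3) implies
$$\sum_I\big(\mathbb Em_I(V_\theta)+\rho\big)\le2(n+1)(\partial_r\Psi+T\rho).\tag{B.4}$$

The rows of $\eta_\theta$ are images of independent standard Gaussian vectors under one linear map. Through $Z^\bullet$, the vector $a_I$ has a preimage of norm $(\theta\lambda|I|)^{-1/2}$. Through $\nu$, it has a preimage of norm at most $1/\Gamma$. Thus both $a_I$ and $a_{I^+}$ have preimages of norm at most
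$$\tau_I=\min\{(\theta\lambda|I|)^{-1/2},\,1/\Gamma\}.$$
For $v,\tilde v\in\{a_I,a_{I^+}\}$, Lemma A.2 therefore yields
$$\sum_{i,j}|\partial_{i,d_I}\partial_{j,v}u|\le\Gamma\tau_I(m_I+\rho),\qquad\sum_{i,j,l}|\partial_{i,d_I}\partial_{j,v}\partial_{l,\tilde v}u|\le\Gamma^2\tau_I^2(m_I+\rho).\tag{B.5}$$
Apply the lemma once more, with a single index $i$, weights $\bar G_c^I$ and direction $e_t$. This gives $\sum_j|\partial_{j,e_t}m_I|\le m_I+\rho$. Integrating along a segment, we find
$$m_I(\tilde x)+\rho\le e\,(m_I(x)+\rho)\tag{B.6}$$
whenever $\tilde x$ and $x$ differ in only one column, by a vector of maximum norm at most $1$.

*Step 3: interpolation.* Write $\nabla_v=(\partial_{j,v})_{j\le N}$ and $\nabla_t=\nabla_{e_t}$. Since $V_\theta+\eta_\theta=\sqrt{1-\theta}X+\sqrt\theta Z+\nu$, Gaussian integration by parts gives
$$2\partial_\theta\Psi=\sum_t\Big(\mathbb E\langle\Sigma_t,\nabla_t^2u(V_\theta)\rangle-(1-\theta)^{-1/2}\,\mathbb E[X_t^\top\nabla_tu(V_\theta)]\Big).$$
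Let $V^{t,s}$ be $V_\theta$ with $X_t$ replaced by $sX_t$, and put $\Omega_t=\mathbb EX_tX_t^\top$. The array $V^{t,0}$ is independent of $X_t$. A Taylor expansion around it shows that the second term in the bracket equals
$$\mathbb E\langle\Omega_t,\nabla_t^2u(V^{t,0})\rangle+\sqrt{1-\theta}\int_0^1(1-s)\,\mathbb E\langle X_t^{\otimes3},\nabla_t^3u(V^{t,s})\rangle\,ds.$$
Now replace $V^{t,0}$ by $V_\theta$ in the Hessian, at the cost of a further third-order term. Since $\|X_t\|_\infty\le1$ and $\|\Omega_t\|_{\max}\le1$,
$$2|\partial_\theta\Psi|\le\Big|\mathbb E\sum_t\langle\Sigma_t-\Omega_t,\nabla_t^2u(V_\theta)\rangle\Big|+\frac32\sum_t\sup_{0\le s\le1}\mathbb E\|\nabla_t^3u(V^{t,s})\|_1.\tag{B.7}$$

*Step 4: telescoping over scales.* For $s=2,3$,
$$\nabla_t^{\otimes s}=\sum_{I\ni t}\big(\nabla_{a_I}^{\otimes s}-\nabla_{a_{I^+}}^{\otimes s}\big).$$
Each difference is a sum of $s$ tensor products. In each product, one factor is $\nabla_{d_I}$ and the others are $\nabla_{a_I}$ or $\nabla_{a_{I^+}}$.

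For $s=3$, (B.5) and (B.6) give
$$\|\nabla_t^3u(V^{t,s'})\|_1\le3e\,\Gamma^2\sum_{I\ni t}\tau_I^2\big(m_I(V_\theta)+\rho\big),\qquad0\le s'\le1.$$
Summing over $t$ produces a factor $|I|$, and $|I|\tau_I^2\le\min\{(\theta\lambda)^{-1},T\}$.

For $s=2$, all derivatives in (B.7) are evaluated at the same point, so we can sum over $t\in I$ before taking absolute values. By (2) and (B.5),
$$\Big|\sum_t\langle\Sigma_t-\Omega_t,\nabla_t^2u\rangle\Big|\le2\Gamma\Delta\sum_I\sqrt{|I|}\,\tau_I(m_I+\rho)\le\frac{2\Gamma\Delta}{\sqrt{\theta\lambda}}\sum_I(m_I+\rho).$$
Inserting these bounds and (B.4) into (B.7), we obtain
$$|\partial_\theta\Psi|\le\mathsf v(\theta)(\partial_r\Psi+T\rho),\qquad\mathsf v(\theta)=C\ell\Big(\Gamma^2\min\Big\{\frac1{\theta\lambda},T\Big\}+\frac{\Gamma\Delta}{\sqrt{\theta\lambda}}\Big).\tag{B.8}$$

*Step 5: moving the threshold.* The function $\mathsf v$ depends on neither $\beta$ nor $r$, and
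$$\delta_1:=\int_0^1\mathsf v(\theta)\,d\theta\le C\Big(\frac{\Gamma^2\ell^2}\lambda+\frac{\Gamma\ell\Delta}{\sqrt\lambda}\Big).$$
Choose $\beta=A/\delta_1$. Then $\delta_1T\rho=ATe^{-\kappa}\le T^{-q}/4$.

The function $\Psi$ is continuous on $[0,1]\times\mathbb R$ and continuously differentiable for $0<\theta<1$. By (B.8), the derivative of $\Psi(\theta,r+\int_0^\theta\mathsf v)$ is at least $-\mathsf vT\rho$. Likewise, the derivative of $\Psi(\theta,r+\int_\theta^1\mathsf v)$ is at most $\mathsf vT\rho$. Hence
$$\Psi(0,r)\le\Psi(1,r+\delta_1)+T^{-q}/4,\qquad\Psi(1,r)\le\Psi(0,r+\delta_1)+T^{-q}/4.\tag{B.9}$$

It remains to remove the smoothing. Since $\beta\delta_1=A$ and there are at most $N^k$ factors,
$$\mathbb 1\{F\le r-\delta_1\}-T^{-q}/8\le U(\cdot,r)\le\mathbb 1\{F\le r+\delta_1\}+T^{-q}/8.$$
Each entry of $\mathsf S(\nu)$ is Gaussian with variance at most $2(n+1)^2\Gamma^2$. Thus $\|\mathsf S(\nu)\|_{\max}\le\delta_2:=C_q\Gamma\ell\sqrt L$, except with probability at most $T^{-q}/8$. Together with (B.9), this gives
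$$\mathbb P(F(X)\le r)\le\mathbb P(F(Z)\le r+3\delta_1+2\delta_2)+T^{-q},$$
and the same with $X$ and $Z$ exchanged. The bound on $\Gamma$ completes the proof. ∎

### Proof of Corollary 1

Put $\lambda=b^2(k^4\ell^4L/T)^{1/3}\le b^2$. Apply Theorem 1 with $\Sigma_t=\mathbb EX_tX_t^\top+\lambda I$, $\Delta=\lambda\sqrt T$ and exponent $q+1$. Both terms of $\delta$ then equal $b(k^4\ell^4L)^{2/3}T^{1/3}$, up to the constant.

The added Gaussian walk has maximum norm at most $C_q\sqrt{\lambda TL}$ with probability at least $1-T^{-q-1}$. This is no larger in order than the other two terms. ∎

### Proof of Proposition 1

For part 1, let $m=\lfloor L/6\rfloor$, so that $L/12\le m\le T$. Put $F(w)=\frac12\max_{j,t}(w_{j,t+m}-w_{j,t})$, with $w_{j,0}=0$. Then $F\in\mathcal F_1$ and $F(\mathsf S(X))\le m/2$ surely.

The Gaussian array has at least $NT/(2m)$ independent increments over windows of length $m$. Each exceeds $2m$ with probability at least $e^{-4m}$. Since $NT\ge e^{6m}$,
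$$\mathbb P(F(\mathsf S(Z))\le m)\le\exp\{-e^{2m}/(2m)\}<1/2.$$
As $m/2\ge L/24$, the claim follows.

For part 2, let $X_t$ be a uniformly chosen column of an $N\times N$ Hadamard matrix, multiplied by an independent sign. Then $\sum_tX_t$ takes at most $(2N)^T$ values. The vector $\sum_tZ_t$ lies in any given cube of side $\sqrt T$ with probability at most $(2\pi)^{-N/2}\le(2/5)^N$. A union bound finishes the proof. ∎

### Proof of Theorem 2

Let $m=\min\{T,\lceil C_1L/r^2\rceil\}$. Split $\{1,\dots,T\}$ into $m$ intervals of length at most $2T/m$. Let $\Pi W$ be the linear interpolation of $W$ between their endpoints, starting from zero.

The array $W-\Pi W$ is independent of $\Pi W$. Its entries are Gaussian with variance at most $C/m$, and they vanish if $m=T$. For large $C_1$, the event $\mathcal D=\{\|W-\Pi W\|_{\max}\le|r|/4\}$ therefore has probability at least $1-1/T$.

Put $W^s=W+s\Pi W$. We claim that, for $0\le s\le5$ and every intersection $\mathcal A$ of finitely many events that each involve at most $k$ rows,
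$$|\mathbb P(W^s\in\mathcal A)-\mathbb P(W\in\mathcal A)|\le Csmk^4L.\tag{B.10}$$
To see this, condition on $W-\Pi W$. The array $\Pi W$ is determined, row by row, by $m$ standardized block sums, which are i.i.d. $N(0,\Sigma)$. In $W^s$, these are multiplied by $1+s$.

Let $\lambda=\Lambda_{\min}(\Sigma)/2$. Write each multiplied block sum as an $N(0,\lambda I)$ vector plus an independent $N(0,(1+s)^2\Sigma-\lambda I)$ vector. Let $u$ be the probability of $\mathcal A$ given the latter vectors. By Gaussian interpolation, the derivative of $\mathbb Eu$ in $s$ is
$$(1+s)\sum_{J=1}^m\mathbb E\langle\Sigma,\nabla_J^2u\rangle,$$
where $\nabla_J^2$ is the Hessian in the $J$th block sum. By (A.2), $\|\nabla_J^2u\|_1\le Ck^4L/\lambda$. This proves (B.10).

Take $s=9\delta/|r|$. On $\mathcal D$, homogeneity and the Lipschitz property give
$$|F(W^s)-(1+s)F(W)|\le s|r|/4.$$
If $r>0$, then on $\mathcal D$ the inequality $F(W)\ge r-\delta$ implies $F(W^s)\ge r-\delta+sr/4>r+\delta$. Applying (B.10) to $\{F\le r+\delta\}$ gives
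$$\mathbb P(F(W)\ge r-\delta)\le\mathbb P(F(W)>r+\delta)+Csmk^4L+1/T.$$
If $r<0$, then on $\mathcal D$ the inequality $F(W)\le r+\delta$ implies $F(W^s)<r-\delta$, and we apply (B.10) to $\{F<r-\delta\}$. In both cases the theorem follows from $m\le1+C_1L/r^2$. ∎

### Proof of Lemma A.3

Either version of Assumption 2 gives $\|\Sigma_\epsilon\|_{\max}\le C$ and
$$\mathbb E[\epsilon_{j,t}^2\mathbb 1\{|\epsilon_{j,t}|>b_T\}]\le Cb_T^2p_T/(NT).$$
Let $\epsilon_{j,t}^\circ=\epsilon_{j,t}\mathbb 1\{|\epsilon_{j,t}|\le b_T\}$. It follows that
$$\mathbb P(\epsilon^\circ\ne\epsilon)\le Cp_T,\qquad\|\mathbb E\epsilon_t^\circ\|_\infty\le\frac{Cb_T}T,\qquad\|\mathbb E\epsilon_t^\circ\epsilon_t^{\circ\top}-\Sigma_\epsilon\|_{\max}\le\frac{Cb_T^2}T.\tag{B.11}$$
Apply Hoeffding's inequality to the products $\epsilon_{i,t}^\circ\epsilon_{j,t}^\circ$, with a union bound over all pairs and intervals. This gives part 2 outside an event of probability $Cp_T$. Part 1 follows because $\delta_{N,T}\le1$ implies $b_T^2\sqrt L\le\sqrt T$.

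For part 3, we argue as ASW do. Put $\mathsf s=\sum_j\|\mathbb A^j\|_\infty\le C$ and $D_n=\sum_{j\le n}\|\hat{\mathbb A}^j-\mathbb A^j\|_\infty$. The identity
$$\hat{\mathbb A}^j-\mathbb A^j=\sum_{i<j}\hat{\mathbb A}^i(\hat{\mathbb A}-\mathbb A)\mathbb A^{j-1-i}$$
gives $D_n\le\xi_{N,T}\,\mathsf s\,(D_n+\mathsf s)$. For small $\xi_{N,T}$, this yields $D_n\le2\mathsf s^2\xi_{N,T}$ for all $n$.

By the Cauchy–Schwarz inequality and parts 1 and 2,
$$\Big\|\frac1T\sum_t\hat\epsilon_t\hat\epsilon_t^\top-\Sigma_\epsilon\Big\|_{\max}\le C\Big(\sqrt{\phi_{N,T}}+b_T^2\sqrt{L/T}\Big).$$
The bound on $\hat\Sigma$ now follows from
$$\|PMQ^\top\|_{\max}\le\|P\|_\infty\|M\|_{\max}\|Q\|_\infty.\tag{B.12}$$
∎

### Proof of Theorem 3

Let $E_t=\sum_{s\le t}\epsilon_s$, with $E_t=0$ for $t\le0$. Then $y_t=\sum_jB_jE_{t-j}$. This gives the Beveridge–Nelson bound
$$\|y_t-\mathcal BE_t\|_\infty\le\sum_jj\|B_j\|_\infty\max_s\|\epsilon_s\|_\infty\le C\max_s\|\epsilon_s\|_\infty.\tag{B.13}$$
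Put $X_t=\mathcal B(\epsilon_t^\circ-\mathbb E\epsilon_t^\circ)$. By (B.11) and (B.13), $\|\mathsf S(x)-\mathsf S(X)\|_{\max}\le Cb_T$ except with probability $Cp_T$.

By (B.11) and (B.12), Theorem 1 applies with $\Sigma_t=\Sigma$, $b=Cb_T$, $\Delta=Cb_T^2$, $q=1$ and a constant $\lambda$. The condition $k\log N\le T$ follows from $\delta_{N,T}\le1$. Dividing by $\sqrt T$ gives the result. ∎

### Proof of Theorem 4

Condition on a sample in $\mathcal E$. Put $E_t^*=\sum_{s\le t}\gamma_s\epsilon_s$ and $\hat E_t^*=\sum_{s\le t}\gamma_s\hat\epsilon_s$, and let $y_t^*=\sum_{s\le t}x_s^*$. Then
$$y_t^*-\mathcal BE_t^*=\sum_j\hat B_j(\hat E_{t-j}^*-E_{t-j}^*)+\sum_j(\hat B_j-B_j)E_{t-j}^*+\sum_jB_j(E_{t-j}^*-E_t^*).$$
By Gaussian tail bounds and Lemma A.3, the following hold with $\mathbb P^*$-probability at least $1-C/T$:
$$\|\hat E^*-E^*\|_{\max}\le C\sqrt{T\phi_{N,T}L},\qquad\|E^*\|_{\max}\le C\sqrt{TL},\qquad\max_t|\gamma_t|\le C_2\sqrt\ell.$$
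Bounding the last sum as in (B.13), we obtain on this event
$$\|Y^*-T^{-1/2}\mathcal BE^*\|_{\max}\le C\delta_{N,T}.$$
On the same event, $\mathcal BE^*=\mathsf S(X)$, where
$$X_t=\gamma_t\mathbb 1\{|\gamma_t|\le C_2\sqrt\ell\}\,\mathcal B\epsilon_t.$$

Conditionally on the sample, the $X_t$ are independent, centered and bounded by $Cb_T\sqrt\ell$. For large $C_2$, the truncated multipliers have variance in $[1-1/T,1]$. Part 2 of Lemma A.3 and (B.12) therefore verify (2) with $\Sigma_t=\Sigma$ and $\Delta=Cb_T^2\sqrt L$.

Theorem 1 gives an error of at most $Ck^4\ell^6b_T^3L$ before division by $\sqrt T$. This proves the first claim. The second follows from Theorem 3. ∎

### Proof of Corollary 2

We may assume that $k\le N$ and that $\eta:=\eta_{N,T}$ is small. Define
$$G(w)=\min_{1\le\|a\|_0\le k}\Big(\frac{T^{-1}\sum_t(a^\top w_t)^2}{a^\top\Sigma a}\Big)^{1/2},\qquad H(u)=\mathbb P(G(W)\le u).$$
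For $k$-sparse $a$, we have $\|a\|_1^2\le Ck\,a^\top\Sigma a$. Grouping the vectors $a$ by their supports shows that $-c_1G\in\mathcal F_k$ for a constant $c_1>0$. This function is positively homogeneous.

The same inequality and Lemma A.3 give, on $\mathcal E$,
$$|\sqrt R-G(Y)|\le C\delta_{N,T}\,G(Y),\qquad|\sqrt{R^*}-G(Y^*)|\le C\delta_{N,T}\,G(Y^*).\tag{B.14}$$

Next we bound $G(W)$ from below. On a fixed support of size $k$, the squared minimum has the law of
$$\Lambda_{\min}\Big(T^{-2}\sum_{n=1}^T\mu_n\zeta_n\zeta_n^\top\Big).$$
Here the $\zeta_n$ are i.i.d. $N(0,I_k)$, and
$$\mu_n=\Big\{4\sin^2\frac{(2n-1)\pi}{4T+2}\Big\}^{-1}\ge\frac{T^2}{\pi^2n^2}$$
are the eigenvalues of the matrix $(\min\{s,t\})_{s,t\le T}$.

Take $m=\lceil32kL\rceil$, which is at most $T$ because $\eta$ is small. The smallest singular value of an $m\times k$ standard Gaussian matrix is at least $\sqrt m-\sqrt k-s$ with probability at least $1-e^{-s^2/2}$ (Davidson and Szarek, 2001, Theorem II.13). With $s=\sqrt m/4$, the squared minimum is at least $1/(4\pi^2m)$ except with probability $e^{-kL}$. A union bound over the supports gives $H(u_0)\le1/T$ for $u_0=c/\sqrt L$.

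For $u\ge u_0$, Theorem 2 yields
$$\mathbb P\big(|G(W)-u|\le C\delta_{N,T}(1+u)\big)\le CL^{7/2}\delta_{N,T}+1/T\le C\eta.$$
Combine this with (B.14) and Theorem 3. It follows that $\mathbb P(\sqrt R<u)$ and $\mathbb P(\sqrt R\le u)$ are both within $C\eta$ of $H(u)$ for $u\ge u_0$. By monotonicity and $H(u_0)\le1/T$, this extends to $u<u_0$. By Theorem 4, the same holds on $\mathcal E$ for $\sqrt{R^*}$ under $\mathbb P^*$. This proves the first claim.

On $\mathcal E$, it also follows that $|H(\sqrt{\hat c_\alpha})-\alpha|\le C\eta$. The jumps of $H$ are at most $C\eta$. Hence, on $\mathcal E$, the quantile $\sqrt{\hat c_\alpha}$ lies between two nonrandom points of $[0,\infty]$ at which $H$ is within $C\eta$ of $\alpha$. Comparing the event $\{R<\hat c_\alpha\}$ with the corresponding events at these two points proves the second claim. ∎
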